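\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\E{{\mathbb E}}
\def\cF{{\cal F}} \def\cG{{\cal G}} \def\cM{{\cal M}}
\def\no{\noindent} \def\wt{\widetilde}
\def\dist{\mathop{\rm dist}\nolimits}
\def\capa{\mathop{\rm cap}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\BBox{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Almost periodicity of Jacobi matrices\\ with absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an ergodic Jacobi matrix with purely absolutely continuous
spectrum is generated by a rotation of a compact abelian group, provided its
density of states belongs to $L\log L$. Thus the Kotani--Last conjecture, in
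its measure-theoretic form, is true in this class. The condition is sharp: if
the logarithm is replaced by any function of slower growth, there are weakly
mixing examples. The proof uses a trace inequality to compare the shifts of
the matrix with its Darboux transforms.
\end{abstract}

\section{Introduction}

In this paper we ask how far from almost periodic the coefficients of a Jacobi
matrix on $\ell^2(\Z)$,
\begin{equation}
(J\psi)(i)=a_{i-1}\psi(i-1)+b_i\psi(i)+a_i\psi(i+1),\qquad a_i>0,\quad b_i\in\R,
\end{equation}
can be if its spectrum is purely absolutely continuous. We call $J$
{\it stationary} if $(a_i,b_i)$ is a uniformly bounded stationary random
sequence with $\E\ln a_0>-\infty$. We call it {\it ergodic} if, in addition, the
sequence is ergodic and $1/a_0$ is bounded. Ergodic discrete Schr\"odinger
operators with bounded potentials correspond to $a_i\equiv1$.

Let $e_i$ be the standard basis. The density of states measure $\nu$ is defined
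by $\int f\,d\nu=\E\langle f(J)e_0,e_0\rangle$. We write $d\nu=\rho\,dx$ when it
is absolutely continuous, and set
\begin{equation}\label{gamma}
A=\exp\E\ln a_0,\qquad \gamma(z)=\int\ln|z-x|\,d\nu(x)-\ln A .
\end{equation}
For ergodic $J$ the function $\gamma$ is the Lyapunov exponent, by the Thouless
formula.

Denote by $T^nJ$ the matrix with coefficients $(a_{i+n},b_{i+n})$. For jointly
stationary matrices put
$$
\dist(J,J')=\left(\E(a_0-a_0')^2+\E(b_0-b_0')^2\right)^{1/2}.
$$
We say that $J$ is {\it almost periodic in the mean} if, for each
$\varepsilon>0$, the integers $n$ with $\dist(T^nJ,J)\le\varepsilon$ form a set
with bounded gaps.

By the theorems of Kotani \cite{Ko} and Remling \cite{Re}, absolutely continuous
spectrum makes the coefficients predictable from their past. The Kotani--Last
conjecture (see \cite{Da}) asserted that in the ergodic case it makes them almost
periodic. Sodin and Yuditskii \cite{SY} proved uniform almost periodicity of
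reflectionless matrices with homogeneous spectrum. The general conjecture was
disproved by Avila \cite{Av}, whose potentials in the continuum are even weakly
mixing, and by Volberg and Yuditskii \cite{VY}; see also \cite{DY,YZ}.

The work closest to ours is \cite{VY}. It treats Parreau--Widom spectra (defined
below) under two further assumptions: all reflectionless measures on the
spectrum are absolutely continuous, and the frequencies of the gaps are
rationally independent. The matrices are then measurable functions on a compact
group, and they are uniformly almost periodic exactly when the Direct Cauchy
Theorem holds in the resolvent domain. So the counterexamples are of two kinds.
In \cite{VY} only continuity on the group is lost, whereas under weak mixing there
is no group at all. This leaves the question of when the conjecture is true in
the sense of ergodic theory. For purely absolutely continuous spectrum, we find
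the exact integrability of $\rho$ which guarantees it.

\begin{theo}\label{Tap}
{\rm (Almost periodicity)}
Let $J$ be ergodic, with almost surely purely absolutely continuous spectrum, and
let
\begin{equation}\label{LlogL}
\int\rho\ln^+\!\rho\,dx<\infty .
\end{equation}
Then $J$ is almost periodic in the mean. The shift on its coefficients is
measurably isomorphic to a rotation of a compact abelian group. In particular,
it has zero entropy.
\end{theo}

\begin{theo}\label{Tsharp}
{\rm (Sharpness)}
Let $\varphi\ge0$ be continuous on $[0,\infty)$ and $\varphi(t)=o(\ln t)$ as
$t\to\infty$. There is an ergodic $J$ with almost surely purely absolutely
continuous spectrum and $\int\rho\,\varphi(\rho)\,dx<\infty$, whose coefficients
form a nonconstant weakly mixing sequence.
\end{theo}

Theorem \ref{Tap} follows from a statement in which absolute continuity does not
appear. Let $\Sigma\subset\R$ be a compact set, regular for the Dirichlet
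problem, and let $g$ be its Green function with pole at infinity. We number the
bounded gaps $G_j$ of $\Sigma$ so that the heights $h_j=\max_{G_j}g$ do not
increase. If there are finitely many gaps, the sequence $h_j$ is continued by
zeros. The set is called {\it Parreau--Widom} if $\sum h_j<\infty$. Let
$\cM(\Sigma)$ be the class of stationary $J$ such that almost surely the spectrum
lies in $\Sigma$, and $A\ge\capa\Sigma$ (the logarithmic capacity).

\begin{theo}\label{Tset}
{\rm (Almost periods and entropy)}

\no{\rm i)} Let $\sum h_j<\infty$ and $\varepsilon>0$. There is a set of integers
$n$ with bounded gaps, depending only on $\Sigma$ and $\varepsilon$, on which
$\dist(T^nJ,J)\le\varepsilon$ for all $J\in\cM(\Sigma)$.

\no{\rm ii)} Every $J\in\cM(\Sigma)$ has zero Kolmogorov--Sinai entropy if
\begin{equation}\label{weak}
\liminf_{K\to\infty}\,K\ln^2\!K\sum_{j>K}h_j^2=0 .
\end{equation}
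\end{theo}

\no{\bf Remarks:}
\begin{itemize}
\item Part i) applies to orthogonal polynomials. Let a half-line Jacobi matrix
have a Parreau--Widom essential spectrum $\Sigma$ and be regular in the sense of
Stahl and Totik, i.e. $(a_1\cdots a_L)^{1/L}\to\capa\Sigma$. Each weak limit of
the empirical distributions of its shifts is carried by right limits, whose
spectra lie in $\Sigma$. It belongs to $\cM(\Sigma)$ by upper semicontinuity of
$\ln a_0$. Hence for the same $n$
$$
\limsup_{L\to\infty}\frac1L\sum_{i=1}^L
\left((a_{i+n}-a_i)^2+(b_{i+n}-b_i)^2\right)\le\varepsilon^2 .
$$
For finitely many gaps, Ces\`aro convergence of regular matrices to the
isospectral torus was conjectured in \cite{Si} and proved in \cite{ELY}.
\item Part ii) goes beyond Parreau--Widom sets: (\ref{weak}) holds whenever
$h_j=o(1/(j\ln j))$.
\item Theorems \ref{Tap} and \ref{Tset} cover Schr\"odinger operators. In
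Theorem \ref{Tsharp} the $a_i$ are allowed to vary, and we do not prove
sharpness under the restriction $a_i\equiv1$.
\end{itemize}

The paper is arranged as follows. Section 2 collects known facts and reduces
Theorem \ref{Tap} to the Parreau--Widom case. In Section 3 we show that each
shift of $J$ is close to a Darboux transform with at most one parameter in each
gap (Lemma \ref{Lmain}). In Section 4 we see that these transforms form a
totally bounded family, which gives Theorems \ref{Tset} i) and \ref{Tap}.
Theorem \ref{Tset} ii) is proved in Section 5 and Theorem \ref{Tsharp} in
Section 6. These last two sections are independent of each other.

\section{Preliminaries}

We shall use the following facts (see \cite{Te} for 1 and 3, and \cite{EY}
for 2).

\no 1) For ergodic $J$ the spectrum is almost surely the support of $\nu$, and
$\gamma\ge0$. By the Ishii--Pastur theorem, the absolutely continuous parts of
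the spectral measures almost surely give no weight to $\{\gamma>0\}$.

\no 2) Let $F$ be a finite union of nondegenerate compact intervals (bands).
Denote by $g_F(z,c)$ and $\omega_F(c,\cdot)$ the Green function and the harmonic
measure of $\overline\C\setminus F$, omitting $c$ if $c=\infty$. Then $g_F=\Im k$,
where the quasimomentum $k$ maps the upper half-plane conformally onto a
half-strip with vertical slits. An open interval $I\subset F$ goes onto a real
interval of length $\pi\omega_F(I)$, over which there is no slit.

\no 3) The matrix
$$
\frac1{a_i}\begin{pmatrix}x-b_i&-1\\ a_i^2&0\end{pmatrix}
$$
has determinant one and takes the state $(u(i),a_{i-1}u(i-1))$ of a solution of
$Ju=xu$ at the site $i$ to its state at $i+1$. Let $J$ be $p$-periodic. We make
it ergodic by a uniformly random shift. If $D(x)$ is the trace of the transfer
matrix over a period, then the spectrum is $\Sigma=\{|D|\le2\}$,
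$\capa\Sigma=A$, and
\begin{equation}\label{rho}
\rho=\frac{|D'|}{\pi p\sqrt{4-D^2}}\quad\mbox{on }\Sigma,\qquad
\int\ln(4-D^2)\,d\nu=0 .
\end{equation}
For any interval $I$, the number $p\nu(I)$ differs by at most 4 from the number
of eigenvalues in $I$ of the restriction of $J$ to a period. The spectral measure
of $e_i$ has the density
\begin{equation}\label{w}
w_i(x)=\frac{|u(i)|^2}{2\pi a_i|\Im u(i)\overline{u(i+1)}|},\qquad |D(x)|<2,
\end{equation}
where $u$ is a Floquet solution. The denominator does not depend on $i$. Thus
$\sqrt{w_iw_{i+1}}\ge1/(2\pi a_i)$ a.e. on $\Sigma$, and integration gives
\begin{equation}\label{alow}
a_i\ge|\Sigma|/2\pi ,
\end{equation}
where $|\Sigma|$ is the Lebesgue measure.

\begin{lemma}\label{LPW}
Under the assumptions of Theorem \ref{Tap}, the spectrum $\Sigma$ is a regular
Parreau--Widom set and $J\in\cM(\Sigma)$.
\end{lemma}

\no{\it Proof.} The derivative of $\gamma(x+iy)$ in $x$ is a constant multiple of
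the conjugate Poisson integral of $\rho$. By (\ref{LlogL}) and Zygmund's
$L\log L$ theorem \cite[Ch.~VII]{Zy}, it converges in $L^1_{\rm loc}(\R)$ as
$y\downarrow0$. Also $\gamma(x+iy)\downarrow\gamma(x)\ge0$ for every $x$. So
$\gamma$ is locally absolutely continuous on $\R$, and by Dini's theorem it is
continuous on $\C$. By 1) it vanishes $\nu$-almost everywhere, hence everywhere
on $\Sigma$. Therefore $\Sigma$ is regular, $\gamma=g$ and $A=\capa\Sigma$.
Finally, $2\sum h_j$ does not exceed the variation of $\gamma$ over the convex
hull of $\Sigma$. \BBox

Below, $r=\max_{x\in\Sigma}|x|$, so that $\|J\|\le r$ for $J\in\cM(\Sigma)$. All
our bounds for $\dist$ come from the next lemma.

\begin{lemma}\label{Lcomp}
Suppose that $\|J\|\le r$ and that in orthonormal bases $(f_i')$ and $(f_i'')$ the
operator $J$ is given by Jacobi matrices $J'$ and $J''$. Let a real bounded
operator $X$ commute with $J$, and let
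$$
Xf_i'=\alpha_if_i''+\beta_if_{i-1}''+(\mbox{terms with }f_l'',\ l<i-1).
$$
If $J'$, $J''$, $\alpha$, $\beta$ are jointly stationary, then
$$
\dist(J',J'')\le4r\left(\E(\alpha_0-1)^2+\E\beta_0^2\right)^{1/2}.
$$
\end{lemma}

\no{\it Proof.} Comparing the coefficients of $f_1''$ and $f_0''$ in
$JXf_0'=XJf_0'$, we find $\alpha_0a_0''=a_0'\alpha_1$ and
$\alpha_0b_0''+\beta_0a_{-1}''=a_0'\beta_1+b_0'\alpha_0$. Hence
\begin{align*}
a_0''-a_0'&=a_0''(1-\alpha_0)+a_0'(\alpha_1-1),\\
b_0''-b_0'&=(b_0''-b_0')(1-\alpha_0)+a_0'\beta_1-a_{-1}''\beta_0 .
\end{align*}
All matrix entries are bounded by $r$, and it remains to take $L^2$ norms. \BBox

\section{Darboux transforms and a trace inequality}

Let $J\in\cM(\Sigma)$, and let $\cF_i$ be the subspace of real sequences in
$\ell^2(\Z)$ which vanish to the right of $i$. Take a real monic polynomial
$Q(x)=\prod_{k=1}^d(x-c_k)$ with no zeros on $\Sigma$, and put
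$$
\cG_i=Q(J)\cF_{i-d}\subset\cF_i .
$$
Since $Q(J)$ is invertible, these subspaces are closed, $\cG_{i-1}$ has
codimension one in $\cG_i$, their intersection is zero and their union is dense.
We obtain an orthonormal basis $(f_i)$ from the conditions
\begin{equation}\label{GS}
f_i\in\cG_i\ominus\cG_{i-1},\qquad Q(J)e_{i-d}\in l_if_i+\cG_{i-1},\qquad l_i>0 .
\end{equation}
Evaluation at the site $i$ shows that
\begin{equation}\label{kappa}
\kappa_i:=f_i(i)=a_{i-d}\cdots a_{i-1}/l_i\in(0,1].
\end{equation}
As $J\cG_i\subset\cG_{i+1}$, the operator $J$ is tridiagonal in this basis. Its
coefficients are found by evaluating $Jf_i$ at the sites $i+1$ and $i$:
\begin{equation}\label{coef}
a_i^Q=a_i\frac{\kappa_i}{\kappa_{i+1}},\qquad
b_i^Q=b_i+a_{i-1}\frac{f_i(i-1)}{\kappa_i}-a_i\frac{f_{i+1}(i)}{\kappa_{i+1}} .
\end{equation}

\no{\bf Definition.} The matrix $J^Q$ with the coefficients (\ref{coef}) is called
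the Darboux transform of $J$ associated with $Q$.

\medskip
This classical transformation is a two-sided version of the QR step; in terms of
solutions it is the double commutation of \cite{GT}. It commutes with the shift,
so all the sequences constructed from it are jointly stationary with $J$.

\begin{lemma}\label{Ldet}
For $J\in\cM(\Sigma)$ we have $\gamma=g$, $A=\capa\Sigma$, and
\begin{equation}\label{det}
\E\ln\kappa_0=-\sum_{k=1}^dg(c_k).
\end{equation}
\end{lemma}

\no{\it Proof.} We argue as in Szeg\H o's limit theorem. Let $M_L$ be the
compression of $Q(J)^2$ to the sites $1,\dots,L$. Its spectrum lies in a fixed
compact subset of $(0,\infty)$. Since $Q(J)^2$ is a band matrix,
$L^{-1}\E\Tr f(M_L)\to\int f(Q^2)\,d\nu$ for polynomials $f$, and therefore for
$f=\ln$. On the other hand, $\det M_L$ is the product over $i\le L$ of the
squared distances from $Q(J)e_i$ to the span of $Q(J)e_1,\dots,Q(J)e_{i-1}$. By
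stationarity, the expected logarithm of the $i$-th distance decreases to
$\E\ln l_0$. Thus $\E\ln l_0=\int\ln|Q|\,d\nu$, and (\ref{gamma}), (\ref{kappa})
give $\E\ln\kappa_0=-\sum\gamma(c_k)$.

Taking $Q=(x-c)(x-\bar c)$ and using $\kappa_0\le1$, we see that $\gamma\ge0$
off $\Sigma$. The function $\gamma-g$ is harmonic in
$\overline\C\setminus\Sigma$ and has nonnegative lower limits on $\Sigma$. Its
value at infinity is $\ln(\capa\Sigma/A)\le0$, so it is identically zero. The
equality $\gamma=g$ extends to $\Sigma$ by monotone convergence along vertical
lines. \BBox

Let $F_K$ be the convex hull of $\Sigma$ with the gaps $G_1,\dots,G_K$ removed
($F_K=\Sigma$ if there are at most $K$ gaps). Its bands are nondegenerate because
$\Sigma$ has no isolated points. The next lemma is a known form of Jacobi
inversion (cf. \cite{Wi,SY}).

\begin{lemma}\label{LR}
Let $F=F_K$ and $n\ge1$. There is a real rational function $R$ with $|R|\le2$ on
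$F$ whose finite poles $c_1,\dots,c_d$ are simple and lie in different gaps of
$F$, and such that $R(z)\sim\lambda z^n$ at infinity, where $\lambda>0$ and
\begin{equation}\label{lambda}
\ln\lambda=-n\ln\capa F+\sum_{k=1}^dg_F(c_k).
\end{equation}
\end{lemma}

\no{\it Proof.} We may assume that $F$ has exactly $K$ gaps. Let $F^j$ be the
part of $F$ to the left of $G_j$. For $c_k\in\overline{G_k}$ consider the numbers
$\sum_k\omega_F(c_k,F^j)$ modulo 1, $j=1,\dots,K$. At the ends of a gap the
harmonic measures equal 0 or 1. As $c_k$ crosses $G_k$ from left to right,
$\omega_F(c_k,F^j)$ changes by $-\delta_{jk}$. Identifying the ends of each gap,
we get a continuous map of degree $\pm1$ between two $K$-dimensional tori. It is
onto. So we can choose the $c_k$, and discard those at the ends of gaps, in such
a way that $n\omega_F+\sum_k\omega_F(c_k,\cdot)$ gives an integer mass to each
band.

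There is then a single-valued analytic function $B$ in $\overline\C\setminus F$
with
$$
-\ln|B(z)|=ng_F(z)+\sum_kg_F(z,c_k).
$$
We take it positive near $+\infty$, so that $B(\bar z)=\overline{B(z)}$. Since
$|B|=1$ on $F$, the function $R=B+1/B$ has equal boundary values, lying in
$[-2,2]$, on the two sides of $F$. Hence it is rational, and it has the stated
properties. \BBox

For a periodic matrix, the discriminant applied to $J$ is the sum of two opposite
shift operators. The stability of this identity was studied in \cite{DKS}, and
rational functions of $J$ were used for general finite-gap sets in \cite{Yu}. We
need an estimate of this kind whose constant depends neither on the number of
gaps nor on the degree.

\begin{lemma}\label{Lmain}
{\rm (shifts and Darboux transforms)}
Let $R$ be as in Lemma \ref{LR} and $Q=\prod(x-c_k)$. Then for all
$J\in\cM(\Sigma)$
\begin{equation}\label{main}
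\dist(T^nJ,J^Q)\le12r\sqrt\delta,
\end{equation}
where
\begin{equation}\label{delta}
\delta=n\ln\frac{\capa F}{\capa\Sigma}+\sum_{k=1}^d(g-g_F)(c_k)
\le n\sum_{j>K}h_j^2+Kh_{K+1}.
\end{equation}
\end{lemma}

\no{\it Proof.} By (\ref{lambda}) and Lemma \ref{Ldet},
\begin{equation}\label{d2}
-\delta=\ln\lambda+n\ln A-\sum g(c_k).
\end{equation}
First we prove the trace inequality
\begin{equation}\label{trace}
\int R^2\,d\nu\le2+4\delta .
\end{equation}
For periodic $J$ and linear $R$ this is an inequality of Korotyaev and Krasovsky
\cite[Theorem 1.1]{KK}. We use their argument, which expresses the difference of
the two sides as the integral of a nonnegative function. Put
$$
v(\theta)=\delta+\int\ln|2\cos\theta-R(x)|\,d\nu(x).
$$
We have $R(x)-2\cos\theta=\lambda\prod_{j=1}^{n+d}(x-z_j)/Q(x)$ for some $z_j$.
Therefore (\ref{gamma}) and (\ref{d2}) give $v(\theta)=\sum_jg(z_j)\ge0$. On the
support of $\nu$ we can write $R=2\cos\phi$ with real $\phi$. The expansion
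$$
\ln|2\cos\theta-2\cos\phi|=-\sum_{j\ge1}\frac2j\cos j\theta\cos j\phi
$$
yields the trace formula
$$
\frac2\pi\int_0^\pi v(\theta)\cos^2\theta\,d\theta
=\delta-\frac14\int(R^2-2)\,d\nu ,
$$
and (\ref{trace}) follows.

Now let $X=R(J)$. By (\ref{GS}), $f_i=Q(J)u$ with $u\in\cF_{i-d}$ and
$u(i-d)=1/l_i$. Since $RQ$ is a polynomial of degree $n+d$ with leading
coefficient $\lambda$, we get $Xf_i\in\cF_{i+n}$ and
$$
Xf_i=\alpha_ie_{i+n}+\beta_ie_{i+n-1}+\cdots,\qquad
\alpha_i=\lambda\kappa_ia_i\cdots a_{i+n-1}>0 .
$$
By (\ref{det}) and (\ref{d2}), $\E\ln\alpha_0=-\delta$.

The reflection $i\mapsto-i$ preserves the class $\cM(\Sigma)$. Applying the same
construction to the reflected matrix, we find a unit vector $f^*$, supported in
$[n,\infty)$, for which $\alpha^*=\langle Xf^*,e_0\rangle>0$ and
$\E\ln\alpha^*=-\delta$. The vectors $f_{-n}$ and $f_{1-n}$ are supported in
$(-\infty,0]$, so together with $f^*$ they are orthonormal. Bessel's inequality
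for $Xe_0$ and (\ref{trace}) give
$$
\E\left(\alpha_{-n}^2+\beta_{1-n}^2+\alpha^{*2}\right)\le\E\|Xe_0\|^2
=\int R^2\,d\nu\le2+4\delta .
$$
Since $t^2\ge1+2\ln t+(t-1)^2$ for $t>0$, it follows that
$\E(\alpha_0-1)^2+\E\beta_0^2\le8\delta$. Lemma \ref{Lcomp}, with $f_i'=f_i$ and
$f_i''=e_{i+n}$, proves (\ref{main}).

It remains to bound $\delta$. The function $g-g_F$ is harmonic in
$\overline\C\setminus F$ and equals $g$ on $F$. Hence $0\le g-g_F\le h_{K+1}$, and
at infinity
$$
\ln\frac{\capa F}{\capa\Sigma}=\int g\,d\omega_F\le\sum_{j>K}h_j\,\omega_F(G_j).
$$
We claim that $\omega_F(G_j)\le h_j$ for $j>K$; this is a version of the
semicircle bound for the Lyapunov exponent on a gap (see \cite[Section 4]{KK}).
By fact 2) of Section 2, the inverse $z(k)$ of the quasimomentum of $F$ extends by
reflection to the open disc with diameter $k(G_j)$, and maps it into
$\C\setminus\Sigma$. In this disc $g(z(k))$ is harmonic and not less than
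$|\Im k|$. Its value at the centre is therefore at least $2/\pi$ times the
radius, that is, at least $\omega_F(G_j)$. This proves the claim and
(\ref{delta}). \BBox

\section{Properties of the Darboux transforms}

A parameter at which the Green function is small has little effect on the
transform. The same is true of a small displacement of the parameters.

\begin{lemma}\label{Lcont}
Let $J\in\cM(\Sigma)$, and let $Q$, $Q'$ be real monic polynomials without zeros
on $\Sigma$. Then
\begin{equation}\label{drop}
\dist(J^{QQ'},J^Q)\le6r\Bigl(\sum_{Q'(c)=0}g(c)\Bigr)^{1/2}.
\end{equation}
If $\deg Q=\deg Q'$ and $|Q'/Q-1|\le\eta\le1$ on $\Sigma$, then
\begin{equation}\label{move}
\dist(J^Q,J^{Q'})\le9r\sqrt\eta .
\end{equation}
\end{lemma}

\no{\it Proof.} We mark the polynomial by a superscript. Since
$\cG_i^{QQ'}\subset\cG_i^Q$, Lemma \ref{Lcomp} applies to these two bases with
$X=1$. Here $\alpha_i=\kappa_i^{QQ'}/\kappa_i^Q$ and $\alpha_i^2+\beta_i^2\le1$.
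Thus
$$
(\alpha_i-1)^2+\beta_i^2\le2-2\alpha_i\le-2\ln\alpha_i,
$$
and (\ref{drop}) follows from (\ref{det}).

For (\ref{move}) take $X=Q'(J)Q(J)^{-1}$, which maps $\cG_i^Q$ onto
$\cG_i^{Q'}$. We have $\|X-1\|\le\eta$. Hence
$\alpha_i=l_i^{Q'}/l_i^Q\ge1-\eta$ and $\alpha_i^2+\beta_i^2\le(1+\eta)^2$, so
that $(\alpha_i-1)^2+\beta_i^2\le5\eta$. \BBox

{\it Proof of Theorem \ref{Tset} i).} Fix $0<\eta<1$. The sequence $h_j$ is
monotone and summable, so $Kh_{K+1}\to0$. For each $n\ge1$ we can therefore choose
$K$ such that $\delta\le\eta$ in Lemma \ref{Lmain}. Call the resulting polynomial
$Q_n$. It has at most one zero in each gap.

Choose $K_0\ge1$ with $\sum_{j>K_0}h_j\le\eta$. The set
$$
Y=\{x\in G_1\cup\dots\cup G_{K_0}:\ g(x)\ge\eta/K_0\}
$$
is compact and disjoint from $\Sigma$. Let $Q_n^0$ be the monic factor of $Q_n$
formed by its zeros in $Y$. The sum of $g$ over the other zeros is at most
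$2\eta$. By (\ref{main}) and (\ref{drop}),
$$
\dist(T^nJ,J^{Q_n^0})\le(12+6\sqrt2)\,r\sqrt\eta .
$$
The polynomials $Q_n^0$ have degree at most $K_0$ and zeros in $Y$. So the positive
integers split into finitely many classes such that, for $n$ and $m$ in one class,
$\deg Q_n^0=\deg Q_m^0$ and $|Q_m^0/Q_n^0-1|\le\eta$ on $\Sigma$. For such $n,m$
we obtain from (\ref{move})
$$
\dist(T^{n-m}J,J)=\dist(T^nJ,T^mJ)\le50r\sqrt\eta .
$$
Fix a representative $m$ in each class. The numbers $\pm(n-m)$, with $n$ in the
class of $m$, together form a set with bounded gaps. None of our choices
depended on $J$. \BBox

{\it Proof of Theorem \ref{Tap}.} By Lemma \ref{LPW} and Theorem \ref{Tset} i),
$J$ is almost periodic in the mean. Hence $a_0$ and $b_0$ have precompact orbits
in $L^2$ under the shift. Bounded functions with precompact orbits form a
shift-invariant algebra, and polynomials in the coefficients are dense in $L^2$
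of their distribution. So every orbit in this space is precompact, which means
that the shift has pure point spectrum. By the Halmos--von Neumann theorem, an
ergodic transformation with pure point spectrum is isomorphic to a rotation of a
compact abelian group. \BBox

For the remaining proofs we need the double commutation formulas (cf.
\cite{GT}). Let the zeros $c_k$ of $Q$ be real and simple. Let $\psi_k$ be a
nonzero real solution of $J\psi_k=c_k\psi_k$ which is square summable at
$-\infty$. Denote by $\psi(i)$ the column $(\psi_k(i))_{k=1}^d$, and put
$\Gamma_i=\sum_{l<i}\psi(l)\psi(l)^\top$. This matrix is positive definite, as the
$c_k$ are distinct. For $t=0,1$ define $f_i^t\in\cF_i$ by
\begin{equation}\label{expl}
\begin{split}
f_i^t(i)&=\left(1+\psi(i)^\top(t+\Gamma_i)^{-1}\psi(i)\right)^{-1/2},\\
f_i^t(l)&=-f_i^t(i)\,\psi(l)^\top(t+\Gamma_i)^{-1}\psi(i),\qquad l<i .
\end{split}
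\end{equation}

\begin{lemma}\label{Lexpl}
We have $f_i^0=f_i$. The vectors $f_i^1$ satisfy
\begin{equation}\label{three}
Jf_i^1=\wt a_if_{i+1}^1+\wt b_if_i^1+\wt a_{i-1}f_{i-1}^1,
\end{equation}
with coefficients given by (\ref{coef}) with $f^1$ in place of $f$. The
corresponding Jacobi matrix $\wt J$ is unitarily equivalent to the restriction of
$J\oplus{\rm diag}(c_1,\dots,c_d)$ to an invariant subspace.
\end{lemma}

\no{\it Proof.} On the union of the $\cF_i$ the pairing
$\langle f,\psi\rangle\in\R^d$ is defined, and
$\langle Jf,\psi_k\rangle=c_k\langle f,\psi_k\rangle$. If $f\in\cF_i$ and
$\langle f,\psi_k\rangle=0$, the formula for the resolvent in terms of Weyl
solutions shows that $(J-c_k)^{-1}f\in\cF_{i-1}$. Iterating, we find
$\cG_i=\{f\in\cF_i:\langle f,\psi\rangle=0\}$. By (\ref{expl}),
\begin{equation}\label{pair}
\langle f_i^t,\psi\rangle=t\,f_i^t(i)\,(t+\Gamma_i)^{-1}\psi(i).
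\end{equation}
So $f_i^0\in\cG_i$. It is a unit vector orthogonal to $\cG_{i-1}$, and
$f_i^0(i)>0$. Hence it equals $f_i$.

Next consider the inner product
$\langle f,f'\rangle+\langle f,\psi\rangle\cdot\langle f',\psi\rangle$. With
respect to it $J$ is symmetric and, by (\ref{expl}) and (\ref{pair}), $f_i^1$ is a
unit vector orthogonal to $\cF_{i-1}$. This gives (\ref{three}). The map
$f\mapsto(f,\langle f,\psi\rangle)$ is an isometry for this product into
$\ell^2\oplus\R^d$, and it intertwines $J$ with $J\oplus{\rm diag}(c_k)$. \BBox

\section{Entropy estimates}

Without the Parreau--Widom condition, (\ref{drop}) no longer allows us to discard
the small gaps. Instead we count the parameters on which a long block of
coefficients approximately depends. We use a consequence of Warren's theorem
\cite{Wa}: $S$ real polynomials of degree at most $D$ in $P$ variables have at
most $(CDS)^P$ sign patterns in $\{-,0,+\}^S$, where $C$ is an absolute constant.

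\medskip
{\it Proof of Theorem \ref{Tset} ii).} Partition the $(a,b)$-plane by finitely
many horizontal and vertical lines of probability zero, and let $\xi_i$ be the
cell containing $(a_i,b_i)$. Such partitions generate, so it is enough to show
that $(\xi_i)$ has zero entropy rate. Constants below may depend on the
partition.

Given $0<\eta<1$, use (\ref{weak}) to choose $K$ with $\ln K\ge1/\eta$ and
$K\ln^2K\sum_{j>K}h_j^2\le\eta^2$. Then
$Kh_{2K}\le(K\sum_{j>K}h_j^2)^{1/2}\le\eta$. Put
$$
M=\lceil\eta^{-1/2}\ln K\rceil,\qquad L=KM .
$$
For $j=1,\dots,M$ apply Lemma \ref{Lmain} with $F=F_{2K}$ and $n=jL$, and call the
polynomial $Q_j$. By (\ref{delta}), $\delta\le6\eta$. For $1\le i\le L$ let
$\xi'_{jL+i}$ be the cell containing the $i$-th pair of coefficients of
$J^{Q_j}$. By (\ref{main}), the probability that $\xi'_{jL+i}\ne\xi_{jL+i}$ tends
to zero with $\eta$, uniformly in $i$ and $j$.

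We now count the values of the word $\xi'$, which has length $LM$. For a fixed $j$,
the solutions $\psi_k$ on $[0,L+1]$ are determined by $\psi_k(0),\psi_k(1)$ and by
$a_0,\dots,a_L,b_1,\dots,b_L$. Summation by parts gives
$$
(\Gamma_1)_{kk'}=a_0\,\frac{\psi_k(1)\psi_{k'}(0)-\psi_k(0)\psi_{k'}(1)}
{c_k-c_{k'}},\qquad k\ne k' .
$$
By (\ref{expl}), (\ref{coef}) and Cramer's rule, $(a_i^{Q_j})^2$ and $b_i^{Q_j}$,
$1\le i\le L$, are therefore rational functions of the above $2L+1$ coefficients
and of the at most $6K$ numbers $\psi_k(0),\psi_k(1),(\Gamma_1)_{kk}$. Their
degrees are $O(KL)$: over the common denominator $(a_1\cdots a_L)^2$ the entries
of the $\Gamma_i$ have degree $O(L)$, and these matrices have order at most $2K$.

Thus $\xi'$ is determined by the signs of $O(LM)$ nonrandom polynomials of degree
$O(KL)$ in at most $2L+1+6KM\le9L$ variables. Since $M=O(\ln^{3/2}K)$, it takes at
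most $\exp(CL\ln K)$ values. By Fano's inequality, the entropy rate of $(\xi_i)$ is
at most
$$
\frac{CL\ln K}{LM}+o(1)\le C\sqrt\eta+o(1),\qquad\eta\to0 .
$$
Hence it is zero. \BBox

\section{A weakly mixing example}

As in \cite{Av}, we destroy almost periodicity by rare phase slips in a sequence of
periodic matrices. There the slips are made by slow deformation. Here they are
made by finitely many solitons, and this keeps the density of states under control.
We describe a periodic matrix by the word $W=((a_i,b_i))_{i=1}^p$.

\begin{lemma}\label{Lslip}
{\rm (phase slip)}
Let $J$ be $p$-periodic with the word $W$. For large $m$ and
$s=\lfloor\sqrt m\rfloor$ there is a word $V$ of length $2sp-1$ such that the
periodic matrix $J_m$ with the word $W^{m-s}VW^{m-s}$ has the following
properties as $m\to\infty$.

\no{\rm a)} $\limsup\|J_m\|\le\|J\|$.

\no{\rm b)} Uniformly over the sites in the copies of $W$, the density (\ref{w})
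for $J_m$ differs by $o(1)$ in $L^1$ from the density for $J$ at the same place
of $W$. In particular, $\rho_m\to\rho$ in $L^1$.

\no{\rm c)} The integrals $\int\rho_m\ln^+\!\rho_m\,dx$ are bounded.
\end{lemma}

\no{\it Proof.} Constants may depend on $J$ but not on $m$. Let $\Sigma$ be the
spectrum of $J$. Apply Lemma \ref{Lmain} with $F=\Sigma$ and $n=1$. Then
$\delta=0$, so $J^Q=TJ$. Let $\wt J$ be the matrix of Lemma \ref{Lexpl} for this
$Q$.

We have $\psi(i+p)=\Lambda\psi(i)$, where $\Lambda$ is real and diagonal with
entries of modulus greater than one. So, up to translation, $f^1_{i+jp}$ is given
by (\ref{expl}) with $t$ replaced by the matrix $\Lambda^{-2j}$. It follows that
\begin{equation}\label{asym}
\|f_i^1-e_i\|_{\ell^1}=O(e^{-c|i|}),\quad i\to-\infty;\qquad
\|f_i^1-f_i\|_{\ell^1}=O(e^{-ci}),\quad i\to+\infty .
\end{equation}
By (\ref{coef}), the coefficients of $\wt J$ approach exponentially those of $J$
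on the left and those of $TJ$ on the right.

Let $V$ be the word of $\wt J$ on the sites $|i|<sp$. We place a period of $J_m$ on
$I=\{|i|<mp\}$, which has $q=2mp-1$ sites. To the left of $V$ it agrees with $J$
and to the right with $TJ$. Hence the restrictions of $J_m$ and $\wt J$ to $I$
differ by $O(e^{-cs})$ in norm.

a) The $c_k$ lie in gaps, so $\|\wt J\|\le\|J\|$. The restriction of $J_m$ to any
$s$ consecutive sites is within $O(e^{-cs})$ of a restriction of $J$ or of
$\wt J$. Cut $\Z$ into such blocks and average over the $s$ ways of doing so. The
average of the decoupled matrices differs from $J_m$ by $O(1/s)$, which gives a).

b) Let $D(x)=2\cos\theta$, $0<\theta<\pi$, and let $u$ be a Floquet solution for
$J$ with multiplier $\zeta=\exp(\sqrt{-1}\,\theta)$ and state $y$ at the site 1. By
(\ref{three}), $\wt u(i)=\sum_lu(l)f_i^1(l)$ solves $\wt J\wt u=x\wt u$. Similarly,
$\sum_lu(l)f_i(l)$ solves the equation for $J^Q=TJ$. It has multiplier $\zeta$, so
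it equals $\mu u(i+1)$ for some $\mu=\mu(x)$. By (\ref{asym}), the states of
$\wt u$ at the sites $1-sp$ and $sp$ are $\zeta^{-s}y+o(1)$ and
$\mu\zeta^sy+o(1)$. The conjugate relations hold as well. Thus, in the basis
$y,\bar y$, the transfer matrix of $J_m$ over $I$ is
$$
{\rm diag}\left(\mu\zeta^{2m},\ \overline{\mu\zeta^{2m}}\right)+o(1).
$$
Its determinant is one, so $|\mu|=1$.

The function $\theta(x)$ is analytic and monotone inside each band. By the
Riemann--Lebesgue lemma, $\mu\zeta^{2m}$ becomes uniformly distributed on the
circle with respect to Lebesgue measure on $\Sigma$. So for large $m$ it stays away
from $\pm1$ outside a set of arbitrarily small measure. Consequently, outside a set
of measure $o(1)$, the transfer matrix is elliptic and has an eigenvector
$y+o(1)\bar y$. Propagate this vector from the two ends of $I$ through the copies
of $W$. At the start of each copy it keeps the same form, up to a unimodular factor.
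By (\ref{w}), the maximum over these sites of the difference of the two densities
tends to zero in measure on $\Sigma$. Both densities have integral one, so the
convergence holds in $L^1$ by Scheff\'e's argument. Averaging over $I$ gives
$\rho_m\to\rho$.

c) Let $D_m$ and $\nu_m$ be the discriminant and the density of states measure of
$J_m$. By (\ref{rho}) and a), it suffices to bound $\int\ln(|D_m'|/q)\,d\nu_m$ from
above. Let $U$ be the closed $q^{-2}$-neighbourhood of $\Sigma$ in $\R$.

By Lemma \ref{Lexpl}, the spectrum of $\wt J$ outside $\Sigma$ consists of at most
$d$ simple eigenvalues. Decoupling $I$ is a perturbation of rank four, so the
restriction of $\wt J$ to $I$ has $O(1)$ eigenvalues outside $\Sigma$. Then the
restriction of $J_m$ has $O(1)$ eigenvalues outside $U$, and
$\nu_m(\R\setminus U)=O(1/q)$. Since $|D_m'|\le e^{Cq}$ on the spectrum, the
integral over $\R\setminus U$ is bounded above.

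For $x\in U$ and $|i|\le mp$, let $\Phi_i$ be the transfer matrix of $J_m$ from the
site 0 to $i$. Let $\Phi_i^0$ be that of $J$ if $i<0$ and that of $TJ$ if $i\ge0$.
Since $|D|\le2+Cq^{-2}$ on $U$, the formula for powers of a unimodular matrix gives
$$
\|\Phi_i^0\|\le C\min\{1+|i|,\tau(x)\},\qquad
\tau=\min\left\{q,\max\{1,|4-D^2|^{-1/2}\}\right\}.
$$
The matrix $(\Phi_i^0)^{-1}\Phi_i$ is a product of factors
$1+O((1+l^2)e^{-c|l|})$ over the sites $l$ between 0 and $i$, so it is bounded. Hence
$\|\Phi_i\|\le C\tau$. Differentiating the transfer matrix over $I$ factor by factor,
we get $|D_m'|\le Cq\tau^4$ on $U$.

Counting eigenvalues separately on $V$ and on the two words $W^{m-s}$, we see that
the distribution functions of $\nu_m$ and $\nu$ differ by $O(s/m)$. The variation of
$\ln\tau$ is $O(\ln q)$. Therefore
$$
\int\ln\tau\,d\nu_m\le\frac12\int\ln^+\frac1{4-D^2}\,d\nu
+O\Bigl(\frac{s\ln q}m\Bigr)=O(1),
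$$
which proves c). \BBox

{\it Proof of Theorem \ref{Tsharp}.} In Lemma \ref{Lslip} the functions
$\rho_m\varphi(\rho_m)$ are uniformly integrable, by c) and $\varphi(t)=o(\ln t)$.
Together with a) and b), this gives
$\int\rho_m\varphi(\rho_m)\,dx\to\int\rho\,\varphi(\rho)\,dx$. It also follows from
b) that the measures of the spectra of $J_m$ have lower limit at least $|\Sigma|$.

Start from a word $W_1$ with two different letters and define
$$
W_{k+1}=W_k^{m_k-s_k}\,V_k\,W_k^{m_k-s_k}
$$
by Lemma \ref{Lslip}. Let $J^{(k)}$ be the periodic matrix with the word $W_k$, and
let $p_k$, $\Sigma_k$, $\rho^{(k)}$ be its period, spectrum and density of states.
Choose $m_k\ge100$ so large that:
\begin{itemize}
\item the length of $V_k$ is at most $2^{-k}p_{k+1}$, and the errors in b) are at
most $2^{-k}$;
\item $\|J^{(k)}\|$ and $\int\rho^{(k)}\varphi(\rho^{(k)})\,dx$ increase by at most
$2^{-k}$ when $k$ is replaced by $k+1$;
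\item $|\Sigma_{k+1}|\ge(1-2^{-k})|\Sigma_k|$.
\end{itemize}
By (\ref{alow}), the numbers $a$, $1/a$, $b$ are then bounded over all letters of all
the words.

Consider the rank one transformation $S$ obtained by cutting and stacking according
to these words (see \cite{Fe}). The $k$-th tower has $p_k$ levels. It is cut into
$2(m_k-s_k)$ columns, and $2s_kp_k-1$ spacers are inserted between the two middle
ones. The total measure is finite, and we normalise it to one. Like every rank one
transformation, $S$ is ergodic. Label the levels of the $k$-th tower by the letters of
$W_k$; the labels for different $k$ agree. Let $(a_i,b_i)$ be the label of $S^i\omega$.
This defines a nonconstant ergodic Jacobi matrix $J=J(\omega)$.

Almost every $\omega$ lies in the $k$-th tower for all large $k$, at a level $i_k$
with $i_k\to\infty$ and $p_k-i_k\to\infty$. So $J(\omega)$ is the strong limit of
$T^{i_k}J^{(k)}$. By b), the spectral densities of $e_0$ for these matrices form a
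Cauchy sequence in $L^1$. Hence the spectral measure of $e_0$ for $J(\omega)$ is
absolutely continuous, and by stationarity the same is true almost surely for all
$e_i$. Averaging over $\omega$ shows that $\rho$ is the $L^1$ limit of $\rho^{(k)}$.
By Fatou's lemma, $\int\rho\,\varphi(\rho)\,dx<\infty$.

We finish with Chacon's argument for weak mixing \cite{Ch}. Let $\chi\circ S=z\chi$,
$|\chi|=1$. Choose functions $\chi_k\to\chi$ in $L^1$, constant on the levels of the
$k$-th tower. If $S^t$ returns a set of measure at least $1/4$ to the same levels of
this tower, then $|z^t-1|\le8\|\chi-\chi_k\|_1$. For large $k$ this applies to
$t=jp_k$ with $0\le j\le(m_k-s_k)/2$. It also applies to $t=(m_k+s_k)p_k-1$, which
takes the first half of the columns to the second. The number $m_k+s_k$ is a sum of
four admissible $j$. Hence both $z^{(m_k+s_k)p_k}$ and $z^{(m_k+s_k)p_k-1}$ tend
to 1, and $z=1$. Thus $S$ is weakly mixing, and so is the sequence of coefficients.
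\BBox

\end{document}
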